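# Instability of Minkowski space in a generic convex cavity with Dirichlet boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behavior of the $3+1$ vacuum Einstein equations inside a static, strictly convex wall with fixed induced metric. The linearized problem at the flat solution has a discrete real spectrum. We prove that, for an open and dense set of walls, the flat solution is nevertheless nonlinearly unstable in every sufficiently high Sobolev norm: arbitrarily small initial data become arbitrarily large at the same order of differentiability. No symmetry is imposed. The instability is caused by Fermi acceleration of light rays in the field of a single weak normal mode.

## 1. Introduction

A *cavity* is a compact smooth domain $D\subset\mathbb R^3$ whose boundary $\Sigma$ has positive definite second fundamental form $B$. Let $\sigma$, $N$ and $H=\operatorname{tr}B$ be the metric, outward normal and mean curvature of $\Sigma$. For an interval $I$ put $M_I=I\times D$, with wall $\mathcal C=I\times\Sigma$, slices $S_t$, and $\Sigma_t=\partial S_t$. We consider the Dirichlet problem
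$$\mathrm{Ric}_g=0,\qquad g_{\mathcal C}=\gamma_0:=-dt^2+\sigma. \tag{1.1}$$

The Minkowski metric $\eta$ is a solution. If $A$ is the second fundamental form of $\mathcal C$, the Brown–York tensor $\Pi=(\operatorname{tr}A)g_{\mathcal C}-A$ of $\eta$ is
$$\Pi=-H\,dt^2+P,\qquad P:=H\sigma-B>0 .$$
This is a Lorentz metric, so (1.1) is well-posed locally in time near $\eta$, by the theorem of An and Anderson [AA]. They present the local theory as the prerequisite for global questions. The first such question is whether $\eta$ is stable.

Energy cannot leave the cavity, as in anti-de Sitter space with reflecting boundary conditions. Instability was observed numerically for a spherical scalar field, in anti-de Sitter space [BR] and in a flat cavity [Ma]. It is usually attributed to a fully resonant spectrum, and backgrounds without such resonances have been expected to be stable [DHMS]. On these grounds, Andrade, Kelly, Marolf and Santos [AKMS] expected nonlinear stability for (1.1) in a round ball; see also [MS].

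We show that a generic convex cavity is unstable. Measure the curvature by
$$\mathcal N_s(g;I)^2=\sum_{j\le s}\int_{M_I}|\nabla^j\mathrm{Riem}_g|^2 ,$$
where $\nabla$ is the connection of $g$ and $|\cdot|$ is the Euclidean norm of the components. This norm involves $s+2$ derivatives of $g$.

**Theorem 1.1.** *There is a set $\mathcal U$ of cavities, open in the $C^\infty$ topology and dense in the $C^2$ topology, with the following property. Let $D\in\mathcal U$, $s\ge s_0(D)$ and $\delta>0$. Then (1.1) has a smooth solution $g$ on some $M_{[0,T]}$ with*
$$\sum_{|\alpha|\le s+2}\|\partial^\alpha(g-\eta)\|_{L^2(S_0)}\le\delta,\qquad \|g-\eta\|_{C^3(M_{[0,T]})}\le\delta ,$$
*where $\partial^\alpha$ runs over spacetime derivatives, and with*
$$\mathcal N_s(g;I)\ge\delta^{-1}$$
*for an interval $I\subset[0,T]$ of length at most one.*

The set $\mathcal U$ is explicit. In §4 we describe the normal modes of (1.1). These are linearized solutions $h$ with time dependence $e^{i\omega t}$, where $\omega$ lies in a discrete set $\operatorname{Spec}D\subset(0,\infty)$. A unit speed billiard trajectory $x(t)$ in $D$ gives a reflected light ray $z(t)=(t,x(t))$. We take $\mathcal U$ to be the set of cavities satisfying the following.

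**Assumption (†).**

1. The billiard in $D$ has a hyperbolic periodic trajectory $x_0$, of period $L$, with a transverse homoclinic trajectory $x_1$.
2. There is a mode $h$ whose frequency satisfies $2\omega\notin\operatorname{Spec}D$, and $n\omega L\notin2\pi\mathbb Z$ for $1\le n\le8$.
3. For this mode the time delay along $x_1$ is nonzero:
$$\mathcal M(h):=\lim_{\epsilon\downarrow0}\ \tfrac12\int_{-\infty}^{\infty}e^{-\epsilon|t|}\,h(\dot z_1,\dot z_1)\,dt\ne0. \tag{1.2}$$

Bessa, Del Magno, Lopes Dias, Gaivão and Torres [BDLGT, Theorem 1.1] proved that condition 1 holds on a $C^2$-open and $C^2$-dense set of cavities. The topological statements in Theorem 1.1 therefore follow from the next result.

**Theorem 1.2.** *In the $C^\infty$ topology, $\mathcal U$ is open, and it is dense in the set of cavities satisfying condition 1.*

The mechanism is as follows. We excite the mode $h$ with a small amplitude $\varepsilon$. Because $2\omega$ is not in the spectrum, the mode persists for a time $\tau/\varepsilon$, with $\tau$ as large as we like. A light ray can wait near $x_0$ and make each excursion along $x_1$ at a favorable phase of the mode. Its frequency then grows like $e^{c\varepsilon t}$. A weak gravitational wave packet following this ray gains an arbitrarily large factor in every high Sobolev norm.

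We know of no earlier theorem deciding the nonlinear stability of (1.1). Moschidis [Mo] proved instability of anti-de Sitter space for the spherically symmetric Einstein–massless Vlasov system. Kehle and Moschidis [KM] proved weak turbulence for a model wave equation on Schwarzschild–anti-de Sitter space, and conjectured norm inflation there for the vacuum equations.

Several ideas used here come from elsewhere. Deducing instability from the unbounded stretching of short waves goes back at least to Koch [Ko], for the Euler equations. Energy growth by timed homoclinic excursions is familiar from Mather's problem and Fermi acceleration [GT], [DFT]. The wave packets are Gaussian beams [Ra], [Sb]. The energy in §3 is a Bel–Robinson energy, used for the boundary problem in [FN], to which we add a wall term.

In §2 we state the local theory and fix the gauge. In §3 we show that approximate solutions are followed by exact ones for long times. Normal modes are studied in §4 and wave packets in §5. The instability is proved in §6 and Theorem 1.2 in §7. We comment on the scope of the result in §8, and prove two technical lemmas in the Appendix.

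## 2. Initial material

We write $\|\cdot\|_j$ for the $C^j$ norm. In derivative counts and in powers of the frequency parameter $\lambda$, the letter $c$ denotes a loss that depends only on $D$, never on $s$. It may increase from line to line. In this section, "close to $\eta$" means close in $C^c$.

The pull-back of a form $h$ to $\mathcal C$ is $h^{\mathsf T}$, and its pull-back to $\Sigma_t$ is $h^\Sigma$. With $\nu$ the outward normal of $\mathcal C$, the Gauss and Codazzi equations are
$$R_{abcd}=R^{\mathcal C}_{abcd}-(A_{ac}A_{bd}-A_{ad}A_{bc}),\qquad R_{abc\nu}=\nabla_aA_{bc}-\nabla_bA_{ac}. \tag{2.1}$$
At a vacuum metric,
$$\mathrm{Ric}'h=-\tfrac12(\Box h+2\,\mathrm{Riem}\cdot h)+\operatorname{sym}\nabla\beta h,\qquad \beta h=\operatorname{div}h-\tfrac12d\operatorname{tr}h .$$

### 2.1. The local theory

If $\mathrm{Ric}_{\hat g}$ vanishes to infinite order on $S_0$, the data induced by $\hat g$ satisfy the constraints and all corner compatibility conditions. The following is [AA, Theorem 1.1] at the solution $\eta$, together with the smoothness and tameness of the solution map from [AA, §7]. It is the only result about the nonlinear boundary problem that we import.

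**Theorem 2.1 (An–Anderson).** *There is $t_0>0$ with the following property. Let $\hat g$ be smooth and close to $\eta$ on $M_{[0,t_0]}$, with $\mathrm{Ric}_{\hat g}$ vanishing to infinite order on $S_0$. Then there is a smooth vacuum metric $g$ on $M_{[0,t_0]}$ with the Cauchy data and wall metric of $\hat g$, and*
$$\|g-\eta\|_j\le C_j\|\hat g-\eta\|_{j+c}\quad\text{for all }j .$$

After a dilation of $D$ we may take $t_0=10$. The next lemma produces compatible data.

**Lemma 2.2.** *Let $g'$ be close to $\eta$ on $M_{[0,1]}$. Suppose that $\|g'\|_j\le C_j\lambda^j$ and $\|\mathrm{Ric}_{g'}\|_j\le C_jr\lambda^j$ for all $j$, where $\lambda\ge1$ and $r\lambda^c$ is small. For each $J$ there is a metric $\hat g$, equal to $g'$ near $t=1$, such that $\mathrm{Ric}_{\hat g}$ vanishes to infinite order on $S_0$ and*
$$\|\hat g-g'\|_j\le Cr\lambda^{j+c},\qquad j\le J .$$
*The constant $C$ depends only on $J$ and the $C_j$.*

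The wall metric of $\hat g$ may differ from that of $g'$ for $t<1$. This initial piece will be discarded at the end.

### 2.2. Gauge fixing

Fix a reference metric $\hat g$ close to $\eta$. For $\eta$, the vector $\partial_t$ is an eigenvector of $A$ with simple eigenvalue zero. Hence $\hat A$ has a unit timelike eigenvector near $\partial_t$. Choose an orthonormal frame $\hat e_\mu$ for which $\hat e_0$ is this eigenvector along $\mathcal C$. To do so, orthonormalize the coordinate frame, then apply a boost extended inward by a cutoff. Let $\hat{\mathcal A}=(\hat\theta,\hat\Gamma)$ be the dual coframe and the connection forms.

Let $g$ be a second metric with $g_{\mathcal C}=\hat g_{\mathcal C}$, equipped with an orthonormal frame and the corresponding forms $\mathcal A=(\theta,\Gamma)$. Put $w=\mathcal A-\hat{\mathcal A}$. We say that $g$ is *in gauge* if
$$\sum_{i=1}^3\partial_iw_i=0\ \text{ on each }S_t,\qquad \theta^{\mathsf T}=\hat\theta^{\mathsf T}. \tag{2.2}$$

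**Lemma 2.3.** *Let $g$ and $\hat g$ be close to $\eta$ on $M_I$, with the same wall metric.*

*(a) After shortening $I$ by $1/2$ at each end, there are a unique diffeomorphism fixing the wall and a unique frame, both near the standard ones, which put $g$ in gauge. Moreover,*
$$\|\mathcal A-\mathcal A_\eta\|_j\le C_j(\|g-\eta\|_{j+c}+\|\hat g-\eta\|_{j+c}).$$

*(b) Suppose $g$ is obtained by Theorem 2.1 from a framed metric $g_1$ which satisfies (2.2) to infinite order on the initial slice. Then no shortening is needed at the initial end, and $\mathcal A$ has there the same Taylor series as the forms of $g_1$.*

*(c) Suppose $g$ solves (1.1) in gauge on $M_{[t-2,t+2]}$, with $\mathcal N_s\le\Lambda$ there. If $m\le s-c$, then near $S_t$ the norm $\|\mathcal A\|_m$ is bounded in terms of $\Lambda$ and $\|\hat g\|_{m+c}$.*

Both lemmas are proved in the Appendix. We now fix an integer $k=k(D)$, much larger than the losses in the three statements above. We put $m=[s/2]$ and take $s$ large compared with $k$.

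## 3. Energy estimates

The main result of this section says that an approximate solution of size $\rho$ is followed by an exact solution for any fixed multiple of the time $1/\rho$, unless $\mathcal N_s$ becomes large first.

**Proposition 3.1.** *There is $\rho_1(D)>0$, and for all $\tau,\Lambda$ there is $r_1(D,s,\tau,\Lambda)>0$, with the following property. Let $\hat g$ be a smooth metric on $M_{[0,T+10]}$, $T\ge10$. Assume that $\hat g_{\mathcal C}=\gamma_0$ for $t\ge1$, that $\mathrm{Ric}_{\hat g}$ vanishes to infinite order on $S_0$, and that*
$$\|\hat g-\eta\|_k\le\rho\le\rho_1,\quad\|\hat g\|_{m+k}\le\Lambda,\quad\|\mathrm{Ric}_{\hat g}\|_1\le r\le r_1,\quad(\rho+r^{1/3})T\le\tau .$$
*Then there is a smooth vacuum metric $g$ on some $M_{[0,T']}$, $T'\ge8$, with $g_{\mathcal C}=\hat g_{\mathcal C}$ and $\|g-\eta\|_3\lesssim\rho+r^{1/2}$. On $M_{[0,8]}$ it satisfies*
$$\|g-\hat g\|_k\le r^{0.53},\qquad\|g-\eta\|_j\le C_j\|\hat g-\eta\|_{j+c}\ \text{ for all }j. \tag{3.1}$$
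*Moreover, one of the following holds.*

*(A) $\mathcal N_s(g;I)>\Lambda$ for a unit interval $I\subset[6,T']$.*

*(B) $T'\ge T$, and $\|g-\hat g\|_k\le r^{0.53}$ on $M_{[0,T]}$.*

The key is an estimate whose exponential rate is $O(\rho)$. Derivatives may be lost freely in the inhomogeneous and cubic terms.

**Lemma 3.2.** *Let $\hat g$ be as above. Let $g$ be vacuum and in gauge on $M_{[0,T_1]}$, with $w$ vanishing to infinite order on $S_0$ and $q=\|w\|_k$ small. Then, with constants depending only on $D$,*
$$\|w\|^2_{L^2(S_t)}\lesssim(1+t)\,e^{C\rho t}\,(rq+r^2+q^3).$$

*Proof.* Let $U_{abcd}=R_{abcd}-\hat R_{abcd}$, each curvature tensor being evaluated in its own frame. Put
$$E_{jl}=U_{0j0l},\qquad Z_{ijl}=U_{ij0l},\qquad\varrho=\tfrac12|E|^2+\tfrac14|Z|^2 .$$
The Ricci contraction of $U$ is $O(r)$, so $|U|^2\lesssim\varrho+r^2$.

*The interior identity.* Subtract the second Bianchi identities of the two metrics, and also their contractions. Up to errors $O(\rho|U|+\rho|w|+r+q^2)$, this gives
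$$\hat e_0Z_{ijl}=\hat e_iE_{jl}-\hat e_jE_{il},\qquad\hat e_0E_{jl}=\hat e_iZ_{ijl}.$$
Hence the vector field $J=\varrho\,\hat e_0-E_{jl}Z_{ijl}\,\hat e_i$ satisfies
$$|\operatorname{div}_{\hat g}J|\lesssim\rho(|U|^2+|w|^2)+rq+q^3. \tag{3.2}$$
The flux into the cavity through the wall is $F=E_{jl}Z_{\nu jl}$.

*The boundary identity.* By (2.2), the two frames identify the tangent vectors of $\mathcal C$, and so also the two normals. Complete $e_0=\hat e_0$ to a local orthonormal frame $e_0,e_1,e_2$ of $\mathcal C$. For $K,L\in\{1,2\}$, write the components of $\hat A$ and of $a=A-\hat A$ as
$$\hat A_{00}=\alpha,\quad\hat A_{0K}=0,\quad\hat A_{KL}=S_{KL},\qquad a_{00}=p,\quad a_{0K}=v_K,\quad a_{KL}=b_{KL}.$$
Put $Q=(\operatorname{tr}S)\,\mathrm{Id}-S$. Let $\partial_0$ and $\partial$ denote covariant derivatives on $\mathcal C$ along $e_0$ and $e_0^\perp$. The quantities $\alpha$, $\nabla\alpha$, $\nabla e_0$, $\partial_0S$ and $\operatorname{div}Q$ are all $O(\rho)$. For the last one we use $\operatorname{div}P=0$.

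Up to $O(\rho|a|)$ in the differentiated terms and $O(r+q^2)$ throughout, (2.1) gives
$$U_{0K0L}=-(\alpha b+pS)_{KL},\qquad U_{\nu K0L}=-(\partial_0b_{KL}-\partial_Lv_K),$$
$$U_{0K0\nu}=\partial_0v_K-\partial_Kp,\qquad U_{\nu K0\nu}=U_{LKL0}=-(Qv)_K .$$
The contracted Codazzi and Gauss equations give
$$\partial_0\operatorname{tr}b=\operatorname{div}v,\qquad\operatorname{div}b-\partial\operatorname{tr}b=\partial_0v-\partial p,\qquad Q\cdot b=\alpha\operatorname{tr}b+p\operatorname{tr}S. \tag{3.3}$$
The error in the last equation is $O(r+q^2)$ in $C^1$.

Write $\equiv$ for equality modulo $O(\rho|a|^2+rq+q^3)$. Then
$$F\equiv(\alpha b+pS)\cdot(\partial_0b-\partial v)-Qv\cdot(\partial_0v-\partial p).$$
By the first equation of (3.3), $pS$ may be replaced by $-pQ$. The third equation then gives
$$pS\cdot(\partial_0b-\partial v)-Qv\cdot(\partial_0v-\partial p)\equiv-\tfrac12\partial_0\big[p^2\operatorname{tr}S+Q(v,v)\big]+\operatorname{div}(pQv)-\alpha p\,\partial_0\operatorname{tr}b .$$
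The first two equations give
$$\alpha b\cdot(\partial_0b-\partial v)\equiv\tfrac12\partial_0\big[\alpha(|b|^2+|v|^2)\big]-\operatorname{div}\big[\alpha bv+\alpha(p-\operatorname{tr}b)v\big]+\alpha(p-\operatorname{tr}b)\,\partial_0\operatorname{tr}b .$$
The terms $\alpha p\,\partial_0\operatorname{tr}b$ cancel in the sum. Thus $F\equiv-\operatorname{div}_{\mathcal C}j$, where $j$ is quadratic in $a$ and
$$2j^0=p^2\operatorname{tr}S+Q(v,v)-\alpha\big(|b|^2+|v|^2-(\operatorname{tr}b)^2\big).$$

Let $\mathfrak E(t)$ be the flux of $J$ through $S_t$ plus the flux of $j$ through $\Sigma_t$. In the rest of this proof, norms are $L^2$ norms on $S_t$ or $\Sigma_t$. We have $\mathfrak E(0)=0$ and
$$\mathfrak E=\int_{S_t}\varrho+\tfrac12\int_{\Sigma_t}\big(Hp^2+P(v,v)\big)+O(\rho)(\|U\|^2+\|a\|^2), \tag{3.4}$$
$$\mathfrak E'\lesssim\rho(\|U\|^2+\|a\|^2+\|w\|^2)+rq+q^3. \tag{3.5}$$

*Control of $b$.* On symmetric forms on $\Sigma$, the system $b\mapsto(\operatorname{curl}b,\,P\cdot b)$ is elliptic because $P>0$. Its kernel is trivial, by the infinitesimal rigidity of ovaloids [Sp, Ch. 12]. Hence
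$$\|b\|\lesssim\|\operatorname{curl}b\|_{H^{-1}}+\|P\cdot b\| .$$
Apply this to $a^\Sigma=b+O(\rho|a|)$. The term $P\cdot a^\Sigma$ is controlled by (3.3).

By the Codazzi equation, $\operatorname{curl}a^\Sigma$ consists, up to $O(\rho|a|)$, of components of the pull-back to $\Sigma_t$ of $\Omega-\hat\Omega$, the difference of the curvature 2-forms. The pull-back of a 2-form $u$ on $D$ is bounded in $H^{-1/2}(\Sigma)$ by $\|u\|+\|du\|$. The Bianchi identity gives $d(\Omega-\hat\Omega)=O(\rho|U|+\rho|w|+q^2)$. It follows that
$$\|a\|\lesssim\|p\|+\|v\|+\|U\|+\rho\|w\|+r+q^2. \tag{3.6}$$

*Control of $w$.* Let $u=u_0\,dt+u_i\,dx^i$ be a spacetime 1-form with $\partial_iu_i=0$. We claim that
$$\|u\|\lesssim\|du\|+\|u^{\mathsf T}\|_{L^2(\Sigma_t)} .$$
For the spatial part, write it as $\operatorname{curl}Y$ with $\|Y\|_{H^1}\lesssim\|u\|$ and integrate by parts. For $u_0$, we have $\Delta u_0=\partial_i(du)_{i0}$; pair this with the Dirichlet solution of $\Delta\zeta=u_0$.

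Apply the claim to $\Gamma-\hat\Gamma$, whose pull-back to $\mathcal C$ is algebraic in $a$. Then apply it to $\theta-\hat\theta$, whose pull-back vanishes. The structure equations give
$$|d(\Gamma-\hat\Gamma)|\lesssim|U|+(\rho+q)|w|,\qquad|d(\theta-\hat\theta)|\lesssim|\Gamma-\hat\Gamma|+(\rho+q)|w| .$$
Therefore $\|w\|\lesssim\|U\|+\|a\|$.

Together with (3.4) and (3.6), this yields $\|U\|^2+\|a\|^2+\|w\|^2\le C\mathfrak E+C(r^2+q^4)$. The lemma follows from (3.5) and Gronwall's inequality. ∎

*Proof of Proposition 3.1.* Theorem 2.1 and Lemma 2.3(a),(b) give a solution in gauge on $M_{[0,9]}$. It satisfies the second bound in (3.1), and $w$ extends smoothly by zero to $t<0$.

Suppose that the solution exists in gauge on $M_{[0,T_1]}$, $T_1\le T$, with
$$\sup_t\|w\|_{L^2(S_t)}\le r^{3/5},\qquad\|w\|_m\le K, \tag{3.7}$$
where $K$ is large in terms of $\Lambda$. Since $(k+2)/(m+2)\le1/10$, interpolation on unit slabs gives $q\le C_Kr^{27/50}$. Since $\rho T\le\tau$ and $T\le\tau r^{-1/3}$, Lemma 3.2 gives
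$$\|w\|^2_{L^2(S_t)}\le C_{K,\tau}\,r^{-1/3}\big(r^{77/50}+r^{81/50}\big)\le C_{K,\tau}\,r^{181/150}.$$
For small $r$ this strictly improves the first bound in (3.7).

Extend $g-\hat g$ past $T_1$ by a Seeley extension in $t$, which preserves the wall metric. Theorem 2.1 and Lemma 2.3(a),(b) continue the solution smoothly, in gauge, to time $T_1+9$. It stays within $C(\rho+q)$ of $\eta$ in $C^{k-c}$. If (A) does not occur, Lemma 2.3(c) gives the second bound in (3.7) beyond $T_1$. For $t\le9$ that bound holds in any case, by the estimate in Theorem 2.1. By continuity, (3.7) persists up to time $8$, and up to time $T$ unless (A) occurs. ∎

## 4. The linearized problem

Let $V$ be the space of trace-free symmetric tensors $E\in H^1(D)$ such that
$$E^\Sigma=-p_EB\quad\text{for some }p_E\in H^1(\Sigma).$$
Then $E_{NN}=Hp_E$. Write $E_N$ for the tangential part of $E(N,\cdot)$, and $(dE)_{ijl}=\partial_iE_{jl}-\partial_jE_{il}$. Define
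$$\mathfrak m(E,F)=\int_DE\cdot F+\int_\Sigma Hp_Ep_F,$$
$$\mathfrak a(E,F)=\tfrac12\int_DdE\cdot dF+\int_\Sigma P(\nabla p_E+E_N,\nabla p_F+F_N).$$
As usual, TT means trace-free and divergence-free.

**Lemma 4.1.** *If $E\in V$ is smooth and TT, then for all $F\in V$,*
$$\mathfrak a(E,F)=-\int_D\Delta E\cdot F-\int_\Sigma(\Delta E)_{NN}\,p_F. \tag{4.1}$$
*The TT subspace of $V$ has an $\mathfrak m$-orthonormal basis of smooth tensors $E_n$ with $-\Delta E_n=\omega_n^2E_n$ and $0<\omega_n\to\infty$.*

*Proof.* Put $W=P(\nabla p_E+E_N)$. All traces of $dE$ vanish. The Codazzi equation for $B$ then gives, on $\Sigma$,
$$(dE)_{NKN}=-(dE)_{LKL}=-W_K .$$
Taking the $NN$ component of $\Delta E_{jl}=\partial_i(dE)_{ijl}$ gives
$$(\Delta E)_{NN}=\operatorname{div}W+B_{KL}(dE)_{NKL}.$$
Integration by parts in $\mathfrak a$ produces the boundary integrand $-p_FB_{KL}(dE)_{NKL}-W\cdot F_N$. The two identities turn the result into (4.1).

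Next, $\frac12\int|dE|^2+\int|\operatorname{div}E|^2$ equals $\int|\nabla E|^2$ up to boundary terms containing only tangential derivatives. After integration by parts on $\Sigma$, these derivatives fall on $E^\Sigma$ or $E_{NN}$, hence on $p_E$. Since $|\operatorname{div}E|\lesssim|dE|$, the form $\mathfrak a+\mathfrak m$ is coercive on $V$. The form $\mathfrak m$ is compact on $V$, so there is a complete discrete system of eigenvectors.

Use tangential difference quotients, in frames adapted to the boundary condition, and then the interior equation. This shows that any solution of $\mathfrak a(E,F)=\int_DJ\cdot F+\int_\Sigma jp_F$ satisfies
$$\|E\|_{H^{l+2}}+\|p_E\|_{H^{l+2}}\lesssim\|J\|_{H^l}+\|j\|_{H^l}+\mathfrak m(E,E)^{1/2}. \tag{4.2}$$
In particular, eigenvectors are smooth.

Let $\mathcal KX$ be the trace-free part of $\operatorname{sym}\nabla X$, for fields $X$ that are normal on $\Sigma$ with $\operatorname{div}X|_\Sigma=0$. Then $\mathcal KX\in V$, with $p=-X_N$. The operator $\operatorname{div}\mathcal K=\frac23\nabla\operatorname{div}-\frac12\operatorname{curl}\operatorname{curl}$ is invertible under these (relative) boundary conditions. So $V$ is the direct sum of its TT subspace and the range of $\mathcal K$, and the projections preserve smoothness. For smooth TT tensors $J$,
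$$\int_DJ\cdot\mathcal KX+\int_\Sigma J_{NN}\,p_{\mathcal KX}=0. \tag{4.3}$$
Apply this with $J=E$ and $J=\Delta E$. By (4.1), the smooth elements of the two summands are orthogonal for both $\mathfrak m$ and $\mathfrak a$. Hence each eigenspace splits accordingly.

Finally, suppose $E$ is TT and $\mathfrak a(E,E)=0$. Then $E=\nabla^2u$ with $u$ harmonic. The conditions $E^\Sigma=-p_EB$ and $\nabla p_E+E_N=0$ say that the vector $\nabla_\Sigma u+(\partial_Nu+p_E)N$ is constant on $\Sigma$. So $u$ is affine and $E=0$. ∎

We put $\operatorname{Spec}D=\{\omega_n\}$. A *mode* is a tensor
$$h=e^{i\omega t}E+\mathcal L_X\eta,\qquad X=e^{i\omega t}X_0, \tag{4.4}$$
where $E$ is a TT eigenvector and $X_0$ is a spatial field equal to $\frac12p_EN$ on $\Sigma$. Then $\mathrm{Ric}'h=0$ and $h^{\mathsf T}=0$.

A tensor has *type $\omega$* if it is of the form $(h'+th'')e^{i\omega t}$, with $h'$ and $h''$ smooth and independent of $t$.

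**Lemma 4.2.** *Let $\omega>0$, and let $R$ be a smooth symmetric form with $\beta R=0$.*

*(a) Suppose that $R$ and a form $b$ on $\mathcal C$ have time dependence $e^{i\omega t}$. Then the problem $\mathrm{Ric}'h=R$, $h^{\mathsf T}=b$ has a solution of type $\omega$, depending linearly and continuously on $(R,b)$. Up to a Lie derivative, its secular term is $te^{i\omega t}E''$, where $E''$ lies in the TT eigenspace of $\omega^2$. There is no secular term if $\omega\notin\operatorname{Spec}D$.*

*(b) Every solution of type $\omega$ with $R=0$ and $b=0$ is the sum of a mode (possibly zero) and a term $\mathcal L_X\eta$, with $X$ of type $\omega$ and tangent to $\mathcal C$.*

*(c) If $R$ is independent of $t$ and $R_{0i}=0$, then $\mathrm{Ric}'h=R$, $h^{\mathsf T}=0$ has a smooth solution independent of $t$.*

*Proof.* For a purely spatial form $k$,
$$(\mathrm{Ric}'k)_{00}=-\tfrac12\partial_t^2\operatorname{tr}k,\qquad(\mathrm{Ric}'k)_{0i}=\tfrac12\partial_t(\operatorname{div}k-d\operatorname{tr}k)_i. \tag{4.5}$$

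(a) Remove the components $b(\partial_t,\cdot)$ by a Lie derivative along a field tangent to $\mathcal C$. Choose a spatial form with the remaining boundary values and with the trace required by (4.5). Correct its divergence by a term $\mathcal KX$. Multiples of $B$ in the boundary data are removed by Lie derivatives along fields normal to $\mathcal C$.

This reduces us to $b=0$ and $R_{0\mu}=0$. Then $\beta R=0$ says that $R$ is TT. It remains to solve $(\Delta+\omega^2)E=J$ in $V$ for a given TT tensor $J$. Use the weak formulation given by (4.1). By (4.3), only TT eigenvectors occur in the expansion of the solution. A resonant component of $J$ is produced by a term $te^{i\omega t}E''$. Smoothness and continuity follow from (4.2).

(b) The operator $\partial_t$ is invertible on tensors of type $\omega$. So $h=k+\mathcal L_X\eta$ with $k$ spatial, and $k$ is TT by (4.5). The time components of $h^{\mathsf T}=0$ force $X$ to be normal on $\mathcal C$. Hence $k=(E'+tE'')e^{i\omega t}$ with $E',E''\in V$, where $(\Delta+\omega^2)E''=0$ and $(\Delta+\omega^2)E'=2i\omega E''$. The symmetry of $\mathfrak a$ gives $E''=0$.

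(c) Try $h=-2u\,dt^2+k$, where $\Delta u=R_{00}$ and $u|_\Sigma=0$. The remaining equation prescribes the three-dimensional linearized Ricci tensor of $k$ to be $R_{ij}+\partial_i\partial_ju$. This tensor satisfies the Bianchi identity, so $k$ exists by the Poincaré lemma. Finally, $k^\Sigma$ is removed by a Lie derivative, because the linearized Weyl embedding problem on an ovaloid is always solvable [Ni]. ∎

**Corollary 4.3.** *Let $h$ be a mode with $E$ and $X_0$ real, and with $2\omega\notin\operatorname{Spec}D$. There is a smooth time-periodic $h_2$ such that*
$$g'_\varepsilon=\eta+\varepsilon\operatorname{Re}h+\varepsilon^2h_2$$
*has wall metric $\gamma_0$ and Ricci tensor $O(\varepsilon^3)$ in every $C^j$.*

*Proof.* The $\varepsilon^2$ coefficient of $\mathrm{Ric}(\eta+\varepsilon\operatorname{Re}h)$ is annihilated by $\beta$ and contains only the frequencies $0$ and $\pm2\omega$. It is invariant under time reversal, so its static part has no $0i$ components. Apply Lemma 4.2(a),(c). ∎

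## 5. Construction of high frequency solutions

Let $g$ be a smooth solution of (1.1) close to $\eta$. We use asymptotic solutions
$$k\sim e^{i\lambda\phi}\sum_{j\ge0}\lambda^{-j}k_j$$
of $\Box k+2\,\mathrm{Riem}\cdot k=0$, of two standard kinds.

* *Gaussian beams* [Ra]. Here $\phi$ is real along a null geodesic with tangent $\nabla\phi$, transverse to $\mathcal C$, and $\operatorname{Im}\phi$ grows quadratically away from the geodesic.
* *Evanescent waves*, for $g=\eta$. Here $\phi$ is independent of $t$ and equals $\xi\cdot x$ in local coordinates on $\Sigma$, and $\operatorname{Im}\phi\gtrsim\operatorname{dist}(\cdot,\Sigma)$. The amplitudes have time dependence $e^{i\omega t}$.

In both cases, the eikonal and transport equations are solved to infinite order on $\{\operatorname{Im}\phi=0\}$. The amplitudes may be prescribed freely on a transverse hypersurface. The form $\beta k$ is an asymptotic solution of the vector wave equation. So if it vanishes to all orders on that hypersurface, then $\mathrm{Ric}'k=O(\lambda^{-\infty})$.

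Put $\zeta=d\phi$ and $\xi=\zeta^{\mathsf T}$. In both cases $|\xi|^2\ne0$ and $\Pi(\xi,\xi)\ne0$. For a beam this holds because $\xi$ is timelike and $P<H\sigma$. For an evanescent wave it holds because $P>0$.

**Lemma 5.1.** *Given $b\sim e^{i\lambda\phi}\sum\lambda^{-j}b_j$ on $\mathcal C$, there are $k$ as above and $f\sim e^{i\lambda\phi}\sum\lambda^{-j}f_j$ such that $h=k+\mathcal L_{f\nu}g$ satisfies $\mathrm{Ric}'h=O(\lambda^{-\infty})$ and $h^{\mathsf T}=b+O(\lambda^{-\infty})$. Here $f\nu$ is extended smoothly into $M$, and*
$$f_0=\frac{\big((\operatorname{tr}b_0)\gamma_0-b_0\big)(\xi,\xi)}{2\,\Pi(\xi,\xi)}. \tag{5.1}$$

*Proof.* We need $\beta k=0$ and $k^{\mathsf T}+2fA=b$ on $\mathcal C$. At each order, this prescribes
$$k_j(\zeta,\cdot)-\tfrac12(\operatorname{tr}k_j)\zeta\qquad\text{and}\qquad k_j^{\mathsf T}+2f_jA .$$
The first expression is onto as a function of $k_j$. Its six-dimensional kernel is spanned by the forms $\zeta\odot Y$ and the trace-free forms on the plane $\xi^\perp\subset T\mathcal C\otimes\mathbb C$. The pull-backs of these to $\mathcal C$ are exactly the forms whose trace over $\xi^\perp$ vanishes. The trace of $A$ over $\xi^\perp$ is $\Pi(\xi,\xi)/|\xi|^2\neq0$. So the system is solvable at every order, and taking this trace gives (5.1). ∎

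For a reflected null geodesic of $g$, let $\mathcal E=-g(\dot z,\partial_t)$ be its energy, in an affine parametrization. It is continuous at reflections. The polarization of a beam is measured by
$$|k_0|_*^2=k_0\cdot\bar k_0-\tfrac12|\operatorname{tr}k_0|^2 .$$
On the ray, this is a norm on the two-dimensional space of admissible $k_0$ modulo the forms $\zeta\odot Y$.

**Proposition 5.2.** *Along a compact reflected null geodesic with transverse reflections, there are forms $h_\lambda$ with*
$$h_\lambda^{\mathsf T}=0,\qquad\|h_\lambda\|_j=O(\lambda^j),\qquad\mathrm{Ric}'h_\lambda=O(\lambda^{-\infty}).$$
*They are $O(\lambda^{-\infty})$ away from the ray, and are Gaussian beams between reflections. The polarization can be prescribed at one point. The action*
$$\lim_{\lambda\to\infty}\lambda^{3/2}\int_{S_t}|k_0|_*^2\,e^{-2\lambda\operatorname{Im}\phi}\,|d\phi(\nu_{S_t})| \tag{5.2}$$
*has the same value at all times other than reflection times. Here $\nu_{S_t}$ is the unit normal of $S_t$.*

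*Proof.* At each reflection, apply Lemma 5.1 with the outgoing phase and $b=-k_{\rm in}^{\mathsf T}$. The trace of $b_0$ over $\xi^\perp$ vanishes, so $f_0=0$. It follows that $|k_0|_*$ is preserved at the reflection. The remaining $O(\lambda^{-\infty})$ boundary value is removed by subtracting an extension of it.

The leading transport equation is $2\nabla_{\nabla\phi}k_0+(\Box\phi)k_0=0$. With the eikonal equation, it shows that the current $|k_0|_*^2e^{-2\lambda\operatorname{Im}\phi}\nabla\operatorname{Re}\phi$ has divergence $o(\lambda^{-3/2})$ in $L^1$. The incoming and outgoing fluxes through $\mathcal C$ agree to the same order. This gives (5.2). ∎

## 6. Acceleration of light rays and instability

We first explain the limit (1.2). There are $t_\pm$ such that $x_1(t)$ approaches $x_0(t-t_\pm)$ exponentially as $t\to\pm\infty$. Since $\omega L\notin2\pi\mathbb Z$, the integrals over $x_0$ are Abel-summable geometric series. Thus $\mathcal M$ is a continuous linear functional on tensors of type $\omega$, and it commutes with differentiation in $\omega$. Integration by parts gives
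$$\mathcal M(\mathcal L_X\eta)=\sum_i2\cos\vartheta_i\,\langle X,N\rangle\big(t_i,x_1(t_i)\big). \tag{6.1}$$
This is an Abel sum over the reflections of $x_1$, and $\vartheta_i$ is the angle of incidence. In particular, it vanishes if $X$ is tangent to $\mathcal C$.

Assume (†). By linearity we may take the mode $h$ to have real $E$ and $X_0$.

**Proposition 6.1.** *There is $c_0>0$ such that the following holds for each $\tau$ and all sufficiently small $\varepsilon$. Let $g$ be a metric on $M_{[1,T]}$, $T\le2\tau/\varepsilon$, with wall metric $\gamma_0$ and*
$$\|g-\eta-\varepsilon\operatorname{Re}h\|_3\le\varepsilon^{3/2}.$$
*Then $g$ has a reflected null geodesic over $[1,T]$ with $\mathcal E(t)\ge\frac12e^{c_0\varepsilon t}\mathcal E(1)$. Its reflections are transverse and separated in time, uniformly in $\tau$ and $\varepsilon$.*

*Proof.* *The unperturbed ray.* Put $q(t)=\frac12h(\dot z,\dot z)$ along a billiard trajectory. Since $e^{i\omega L}\ne1$, there is a function $\psi$ on the periodic orbit, in phase space, such that $q=\frac d{dt}(e^{i\omega t}\psi)$ along every time translate of $x_0$. Then $\mathcal M(h)$ is the limit of $\int q\,dt-[e^{i\omega t}\psi]$ over long segments of $x_1$.

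We use the standard shadowing of a transverse homoclinic orbit [KH]. For $n_*$ large and any integers $n_j\ge n_*$, there is a trajectory $x(t)$ which follows $x_1(t-s_0)$, $x_1(t-s_1),\dots$ in turn, with
$$s_{j+1}-s_j=n_jL+t_+-t_-+o(1).$$
Here $o(1)$ is exponentially small in $n_*$, uniformly in $j$. With $s_0$ fixed, changing $n_j,n_{j+1},\dots$ changes $s_j$ by $o(1)$. Divide time into blocks at the midpoints between the $s_j$. Then
$$\int_{\text{block }j}q\,dt=m_j+\Psi_{j+1}-\Psi_j,\qquad m_j=e^{i\omega s_j}\big(\mathcal M(h)+o(1)\big), \tag{6.2}$$
with $\Psi_j$ bounded.

By condition 2 of (†), the multiples of $\omega L$ come within $\pi/9$ of every angle. We can therefore choose $s_0$ and then the $n_j$ successively, in a bounded range, so that
$$m_j=i|m_j|e^{i\chi_j},\qquad|\chi_j|\le\pi/8,\qquad|m_j|\ge\tfrac12|\mathcal M(h)| .$$
This fixes a hyperbolic trajectory, independent of $\tau$ and $\varepsilon$.

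*The perturbed ray.* Extend $g$ by a bounded time at both ends, with comparable bounds. Describe a reflection by its time $t$ and its position and direction $Y$. The reflection map of $g$ sends $Y$ to $\mathsf b(Y)+O(\varepsilon)$, where $\mathsf b$ is the billiard map and the error depends continuously on $(Y,t)$.

Along our hyperbolic orbit, the operator $(\delta Y_i)\mapsto(\delta Y_{i+1}-d\mathsf b\,\delta Y_i)$ has a bounded right inverse on $\ell^\infty$. Given a finite sequence $Y_i$ within $C\varepsilon$ of the orbit, define the times $t_i$ recursively by the flight times of $g$. Brouwer's theorem then gives a true ray of $g$ whose $Y_i$ lie within $C\varepsilon$ of the orbit.

*The phase.* Let $t_i^0$ be the unperturbed reflection times and $y_i$ the perturbed reflection points. Put $\Theta_i=\omega(t_i-t_i^0)$, with $\Theta_0=0$, and let $q_i$ be the integral of $q$ over $[t_i^0,t_{i+1}^0]$. The null condition and Hamilton's equation for $\mathcal E$ give
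$$t_{i+1}-t_i=|y_{i+1}-y_i|+\varepsilon\operatorname{Re}(e^{i\Theta_i}q_i)+O(\varepsilon^{3/2}),$$
$$\log(\mathcal E_{i+1}/\mathcal E_i)=-\varepsilon\operatorname{Re}(i\omega e^{i\Theta_i}q_i)+O(\varepsilon^{3/2}).$$

Sum these over $O(1/\varepsilon)$ reflections. Length is stationary at a billiard trajectory, so $\sum|y_{i+1}-y_i|$ differs from its unperturbed value by $O(\varepsilon)$. The phase $\Theta$ changes by $O(\varepsilon)$ per block. By summation by parts, the terms $\Psi_j$ in (6.2) therefore contribute $O(\varepsilon)$. Indexing now by blocks, and with constants depending on $\tau$,
$$\Theta_n=-\varepsilon\omega\sum_{j<n}|m_j|\sin(\Theta_j+\chi_j)+O(\varepsilon^{1/2}),$$
$$\log(\mathcal E_n/\mathcal E_0)=\varepsilon\omega\sum_{j<n}|m_j|\cos(\Theta_j+\chi_j)+O(\varepsilon^{1/2}).$$
The sum in the first line is pushed back toward zero as soon as its modulus exceeds $\pi/8+C\varepsilon^{1/2}$. Hence $|\Theta_n|\le\pi/8+o(1)$, and every cosine in the second line is at least $1/2$. The blocks have bounded length, so the result follows. ∎

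**Proof of Theorem 1.1 for $D\in\mathcal U$.** Fix $s$ and $\delta$. We choose $\tau$ large, then $\varepsilon$ small, and then $\lambda$ large. Put $T=\tau/\varepsilon$.

*Step 1: the background.* Apply Lemma 2.2, with $\lambda=1$, to the metric $g'_\varepsilon$ of Corollary 4.3. Then apply Proposition 3.1 up to time $T+12$, with $\rho=C\varepsilon$, $r=C\varepsilon^3$ and $\Lambda\ge\delta^{-1}$. By (3.1), the solution is within $O(\varepsilon)$ of $\eta$ in $C^{s+2}$ near $t=1$.

If (A) occurs, the restriction to $t\ge1$ proves the theorem. Otherwise we obtain a solution $g_\varepsilon$ of (1.1) on $M_{[1,T+12]}$. It satisfies the hypothesis of Proposition 6.1, since $r^{0.53}=o(\varepsilon^{3/2})$. Fix $\varepsilon$ and the accelerated ray.

*Step 2: the wave packet.* Choose $t_*\in[2,3]$ at which the ray is in the interior. Normalize so that $\mathcal E(t_*)=1$. Then $\mathcal E\gtrsim e^{c_0\tau}$ on $[T-1,T]$. Take the beam $h_\lambda$ of Proposition 5.2 with action $1$, and with $k_0$ spatial, transverse and trace-free on the ray at time $t_*$. Put
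$$g'=g_\varepsilon+\mu\operatorname{Re}h_\lambda,\qquad\mu=\delta_1\lambda^{-s-5/4}.$$
On $S_{t_*}$, the derivatives of $\mu h_\lambda$ of order at most $s+2$ have $L^2$ norm at most $C\delta_1+o(1)$ as $\lambda\to\infty$. Here $C$ is independent of $\tau$ and $\varepsilon$. Fix $\delta_1$ with $C\delta_1\le\delta/2$.

We have $\|\mathrm{Ric}_{g'}\|_j=O(\mu^2\lambda^{j+2})$. Apply Lemma 2.2, with $J$ large, and then Proposition 3.1, both starting at time $1$. Now $\rho=C\varepsilon$ and $r=\lambda^{-2s+c}$. The norm $\|\hat g\|_{m+k}$ stays bounded as $\lambda\to\infty$, so we can fix $\Lambda\ge\delta^{-1}$ independently of $\lambda$. We obtain a vacuum metric $g$ which solves (1.1) for $t\ge2$.

Near $t_*$, (3.1) gives
$$\|g-\hat g\|_0\le\lambda^{-1.06s+c},\qquad\|g-\hat g\|_j=O(\lambda^{j-s+c})$$
for a fixed $j$ as large as we please. Interpolation gives $\|g-\hat g\|_{s+2}=O(\lambda^{-0.06s+c})$, which tends to zero when $s$ is large. So $g$, restricted to $t\ge t_*$, satisfies both smallness conditions of the theorem. If (A) occurs, we are done.

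*Step 3: the final norm.* In case (B), $\|g-g'\|_3\le\lambda^{-1.06s+c}=o(\mu)$ near time $T$. Choose a closed subinterval of $(T-1,T)$, of definite length, without reflections. Over it, let $\mathcal T$ be a tube about the ray of radius $C\lambda^{-1/2}$, containing at least half of the integral (5.2).

From each point of $\mathcal T$, follow the $g$-geodesic with initial velocity $\partial_t$. Express $\mathrm{Riem}_g$ in a parallel frame, and take its $s$-th finite difference with step $\pi/(\lambda\mathcal E)$. In $L^2(\mathcal T)$, this difference is at most
$$C(\lambda\mathcal E)^{-s}\,\mathcal N_s(g;[T-1,T]).$$

We now bound it from below. Over these short distances, the geodesics and parallel frames of $g$ and $g_\varepsilon$ differ by $O(\mu)$. So the curvature components are those of $g_\varepsilon$, plus $\mu\operatorname{Re}\mathrm{Riem}'h_\lambda$, plus $o(\mu\lambda^2)$. The first term has $s$-th difference $O(\lambda^{-s})=o(\mu\lambda^2)$. The second has amplitude comparable to $\mu\lambda^2\mathcal E^2|k_0|_*e^{-\lambda\operatorname{Im}\phi}$, and to leading order it changes sign at each step.

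By (5.2), for large $\lambda$,
$$\mathcal N_s(g;[T-1,T])^2\gtrsim(\lambda\mathcal E)^{2s}\,\mu^2\lambda^4\mathcal E^4\,\lambda^{-3/2}\mathcal E^{-1}=\delta_1^2\,\mathcal E^{2s+3}\gtrsim\delta_1^2e^{(2s+3)c_0\tau}.$$
The constants are independent of $\tau$ and $\varepsilon$. For $\tau$ large, the right side exceeds $\delta^{-2}$. ∎

## 7. Generic cavities

### 7.1. Absence of resonance

Let $D_u=F_u(D)$ be a family of cavities, with the diffeomorphisms $F_u$ depending linearly on $u$. Locally in $u$, pull-back followed by an analytic family of bundle automorphisms identifies the spaces $V$, preserving $p_E$. The forms $\mathfrak a$, $\mathfrak m$ and the TT projection are then analytic in $u$.

By Rellich's theorem [Ka, Ch. VII], the TT eigenvalues and eigenvectors split into real analytic branches. Differentiating the Rayleigh quotient gives $|\partial_u\omega^2|\lesssim1+\omega^2$, so each branch continues over any compact parameter interval. The same identification and (4.2) show that eigenvalues and spectral projections depend continuously on $D$ in the $C^\infty$ topology.

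**Lemma 7.1.** *For each $\Lambda$, the cavities having no $\omega\le\Lambda$ with $\omega,2\omega\in\operatorname{Spec}D$ form an open dense set.*

*Proof.* Openness follows from continuity. Join $D$ to the unit ball by the linear family of support functions. If the ball has no pair $\omega,2\omega$ in its spectrum, then no two branches are identically in ratio $2$. Resonances then occur for only countably many $u$. So it suffices to treat the ball.

Expand a TT solution of $(\Delta+\omega^2)E=0$ in tensor harmonics. In even parity, $E(x,x)$ solves the Helmholtz equation, so $E_{rr}$ has radial factor $j_\ell(\omega r)/r^2$. In odd parity, $E(x,\cdot)$ solves it, so the mixed components have radial factor $j_\ell(\omega r)/r$. The equation $\operatorname{div}E=0$ determines the other components, and regularity forces $\ell\ge2$.

The boundary condition says that the trace-free part of $E^\Sigma$ vanishes. This gives
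$$F(\omega):=\omega j_\ell'(\omega)+\mathsf p(\omega)j_\ell(\omega)=0,$$
where $\mathsf p=2$ in odd parity and $\mathsf p=1+\frac12\ell(\ell+1)-\omega^2$ in even parity.

Let $G$ be the same expression with the second spherical Bessel function $y_\ell$ in place of $j_\ell$. Then
$$\mathsf S(z)=e^{2iz}\,\frac{G+iF}{G-iF}$$
is a rational function over $\mathbb Q(i)$. At an eigenvalue, $G\ne0$ by the Wronskian identity, so $\mathsf S(\omega)=e^{2i\omega}$. By Lindemann's theorem, $\omega$ is transcendental. If $\omega$ and $2\omega$ are eigenvalues belonging to $\mathsf S_1$ and $\mathsf S_2$, it follows that
$$\mathsf S_2(2z)=\mathsf S_1(z)^2\quad\text{identically in }z .$$

Near $z=0$ we have $e^{-2iz}\mathsf S(z)=1+C_\ell\,d\,z^{2\ell+1}+\cdots$. Here $C_\ell\ne0$ depends only on $\ell$, and
$$d=\frac{\mathsf p(0)+\ell}{\mathsf p(0)-\ell-1}.$$
Comparing leading terms gives $\ell_1=\ell_2=\ell$ and $d_1=4^\ell d_2$. But $d<0$ in odd parity and $d>0$ in even parity. So the parities agree and $d_1=d_2\ne0$, a contradiction. ∎

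### 7.2. Variation of a mode

Let $h$ be a mode of frequency $\omega$. Let $a$ and $\Pi'=(\operatorname{tr}a)\gamma_0-a$ be the corresponding variations of $A$ and $\Pi$. For $\varphi\in C^\infty(\Sigma)$, let $\mathcal S\varphi$ be the solution given by Lemma 4.2(a) of
$$\mathrm{Ric}'(\mathcal S\varphi)=0,\qquad(\mathcal S\varphi)^{\mathsf T}=-2\varphi a .$$

This describes the variation of $h$ when $\Sigma$ moves with velocity $\varphi N$. Indeed, decomposing $h$ along the analytic branches continues it to a family $h_u$ of sums of modes of $D_u$. By adding a Lie derivative along a field vanishing on $\mathcal C$, arrange that $h(N,\cdot)=0$ on $\mathcal C$. Differentiating $h_u^{\mathsf T}=0$ gives
$$\dot h^{\mathsf T}=-(\mathcal L_{\varphi N}h)^{\mathsf T}=-2\varphi a .$$
Also, $\dot h$ is a linearized solution of type $\omega$. By Lemma 4.2(b),
$$\dot h\simeq\mathcal S\varphi, \tag{7.1}$$
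where $\simeq$ means equality modulo modes and Lie derivatives along fields tangent to $\mathcal C$.

Now take $\varphi=\chi e^{i\lambda\xi\cdot x}$ in local coordinates on $\Sigma$, with $\chi$ a cutoff. Apply Lemma 5.1 in the evanescent case, and remove the error by Lemma 4.2(a). This gives
$$\mathcal S\varphi\simeq k+\mathcal L_{fN}\eta+O(\lambda^{-\infty}),\qquad f=-\varphi\,\frac{\Pi'(\xi,\xi)}{P(\xi,\xi)}+O(\lambda^{-1}). \tag{7.2}$$
Here $k$ is bounded, and decays exponentially at distance $1/\lambda$ from the wall.

In particular, the secular term of $\mathcal S\varphi$ is $O(\lambda^{-\infty})$. As a distribution in $\varphi$, it is therefore smooth. On a branch, the secular term is $i\dot\omega\,te^{i\omega t}E$. Hence, for every branch through $\omega$,
$$|\dot\omega|\le C\|\varphi\|_{L^1(\Sigma)}. \tag{7.3}$$

### 7.3. Proof of Theorem 1.2

Transverse homoclinic trajectories persist, and they depend continuously on $D$ with uniform exponential tails. Together with the continuity of the spectral projections, this shows that (†) is open. To prove density, let $D$ satisfy condition 1. We make a sequence of arbitrarily small perturbations.

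*Step 1: an auxiliary ray.* Choose a reflection point $y$ of $x_1$ which is not a reflection point of $x_0$. One exists, since otherwise $x_1$ would use finitely many chords and would coincide with $x_0$. The point $y$ is isolated among the reflection points of $x_1$, and $x_1$ visits it at finitely many times $t_1<\dots<t_n$. We arrange that there is a transverse billiard trajectory $x_2$ with
$$x_2(t_1)=y,\qquad x_2(t_i)\ne y\quad\text{for }i>1. \tag{7.4}$$

Start a trajectory from $y$ whose next reflection point $y'$ lies outside the closure of the reflection points of $x_1$. Each of its finitely many returns to $y$ up to time $t_n+1$ is a critical point of the length of inscribed polygons from $y$ to $y$. Change $B$ at $y'$ by $u\sigma$, keeping the point and its tangent plane fixed. This can be done without affecting $x_0$, $x_1$ or the chosen trajectory segment.

The Hessian of each length function changes by $-2u\sum\cos\vartheta\,|\delta y|^2$, summed over the visits to $y'$. This form is definite on the kernel of the Hessian, because a Jacobi field vanishing at two consecutive reflections is zero. So for small $u\ne0$ all these critical points are nondegenerate, hence isolated. A slight change of the initial direction now gives (7.4).

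Under further small perturbations, we continue $y$ as the reflection point at time $t_1$. Its visits are then among the continuations of the original ones, and (7.4) persists.

*Step 2: the period.* Let $\varphi\ge0$ equal $1$ at a reflection point of $x_0$ and have small $L^1$ norm. Then $\dot L=\sum2\varphi\cos\vartheta$ is bounded below. By (7.3), $\omega L$ has nonzero derivative along any prescribed finite set of branches. By Baire's theorem, we may assume that $n\omega L\notin2\pi\mathbb Z$ for all $\omega\in\operatorname{Spec}D$ and $1\le n\le8$.

*Step 3: a mode which is visible at $y$.* Put $\kappa(\omega)=\sum_i\cos\vartheta_i\,e^{i\omega t_i}$, summed over the visits of $x_1$ to $y$. We claim that some mode satisfies
$$\kappa(\omega)\ne0,\qquad(\Pi')^\Sigma(y)\notin\mathbb C\,P. \tag{7.5}$$

For a linearized solution with $h^{\mathsf T}=0$, let $E=(\mathrm{Riem}'h)_{0\cdot0\cdot}$. The linearized Gauss, Codazzi and Bianchi equations, as in §3, read
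$$E^\Sigma=-pB,\qquad\partial_tv=\nabla p+E_N,\qquad\partial_t^2b=\nabla\partial_tv-(dE)_{N\cdot\cdot}\,.$$
So the class of $\partial_t^2(\Pi')^\Sigma(y)$ modulo $P$ equals $\ell(E(t))$, where $\ell$ is a fixed linear function of the spatial 2-jet of $E$ at $y$. If (7.5) fails for all modes, then
$$\sum_i\cos\vartheta_i\;\ell\big(E(t+t_i)\big)=0 \tag{7.6}$$
for every $E(t)=e^{\pm i\omega_nt}E_n$.

Let $E_\lambda$ be the tensor $E$ of a beam $h_\lambda$ along $x_2$. After a change of size $O(\lambda^{-\infty})$, it is TT and lies in $V$. It solves the wave equation up to $O(\lambda^{-\infty})$. By (4.1) and Duhamel's formula, it differs from a series in the $e^{\pm i\omega_nt}E_n$ by $O(\lambda^{-\infty})$ in the $\mathfrak m$-norm.

Mollify in $t$ at scale $\lambda^{-3}$. By (4.2), the series now converges in $C^2$, and the difference is $O(\lambda^{-\infty})$ in $C^2$. Thus (7.6) holds for the mollified beam, up to $O(\lambda^{-\infty})$. By (7.4), only the term $i=1$ contributes at $t=0$. We conclude that $\ell(E_\lambda(t_1))=o(\lambda^3)$ for every polarization.

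On the other hand, at this reflection $\Pi'=\lambda e^{i\lambda\phi}\pi_0+O(1)$. The trace-free part of $\pi_0$ on $\xi^\perp$ is a nonzero multiple of the incoming polarization. So $\pi_0$ ranges over a two-dimensional space. The equation $\operatorname{div}\Pi'=0$ gives $\pi_0(\xi,\cdot)=0$. Since $\xi(\partial_t)\ne0$, the form $\pi_0$ is determined by $\pi_0^\Sigma$. Hence $\pi_0^\Sigma\notin\mathbb CP$ for some polarization, and then $\ell(E_\lambda(t_1))$ has exact order $\lambda^3$. This contradiction proves (7.5).

*Step 4: the time delay.* Fix a mode $h$ satisfying (7.5). Suppose that, for all cavities near $D$, the functional $\mathcal M$ vanishes on all modes with frequency near $\omega$. Consider the distribution
$$\mathcal D(\varphi)=\mathcal M(\mathcal S\varphi).$$
If $\varphi$ is supported in a small punctured neighborhood of $y$, the deformation leaves $x_0$ and $x_1$ unchanged. Differentiating $\mathcal M(h_u)=0$, and using (7.1) and (6.1), gives $\mathcal D(\varphi)=0$.

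So near $y$, the distribution $\mathcal D$ is supported at $y$. Take coordinates centered at $y$, and let $\chi=1$ near $y$. Then $\mathcal D(\chi e^{i\xi\cdot x})$ is a polynomial in $\xi$.

We evaluate this polynomial by (7.2). The ray is transverse to the wall, so $\mathcal M(k)=O(1/\lambda)$. By (6.1),
$$\lim_{\lambda\to\infty}\mathcal D(\chi e^{i\lambda\xi\cdot x})=-2\kappa(\omega)\,\frac{\Pi'(\xi,\xi)}{P(\xi,\xi)}\bigg|_{(0,y)} .$$
A polynomial which is bounded on every ray is constant. By (7.5), the right side is not constant in $\xi$. This is a contradiction.

Thus there are cavities arbitrarily near $D$ with a mode satisfying $\mathcal M\ne0$ and $n\omega L\notin2\pi\mathbb Z$ for $1\le n\le8$. These conditions are open, so Lemma 7.1 lets us also arrange $2\omega\notin\operatorname{Spec}D$. This proves Theorem 1.2, and completes the proof of Theorem 1.1. ∎

## 8. Concluding remarks

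**Remark 8.1.** The non-resonance condition $2\omega\notin\operatorname{Spec}D$ is used to *produce* the instability, since it keeps the driving mode intact. The resonance responsible for the growth is between that mode and a light ray. No further resonance among the eigenfrequencies is needed.

**Remark 8.2.** The billiard in the round ball is integrable, so the ball does not satisfy (†). Theorem 1.1 does not decide its stability. It does show that the stability expected in [AKMS] cannot hold throughout any $C^2$ neighborhood of the round wall. The $C^2$ topology enters only through [BDLGT]; all perturbations in §7 are small in $C^\infty$.

**Remark 8.3.** The solutions constructed here stay close to $\eta$ in $C^3$, and their data are small in a given $H^{s+2}$ norm rather than in $C^\infty$. We have not shown that trapped surfaces or singularities form, nor that a single solution grows without bound.

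## 9. Appendix

*Proof of Lemma 2.2.* Let $(g'_S,K')$ be the Cauchy data of $g'$. Look for exact vacuum data of the form $((1+u)g'_S,\ K'+\mathcal KY)$, where $u$ and $Y$ vanish on $\Sigma$ and $\mathcal KY$ is the trace-free part of $\operatorname{sym}\nabla Y$. At the flat data, the linearized constraints are $(-2\Delta u,\operatorname{div}\mathcal KY)$, which is an invertible elliptic Dirichlet system. The implicit function theorem and Schauder estimates give a solution of size $O(r\lambda^{j+c})$ in $C^j$.

Keep the components $g'_{0\mu}$, and determine the higher time derivatives of $g_{ij}$ on $S_0$ recursively from $\mathrm{Ric}_{ij}=0$. By the constraints and the Bianchi identity, the full Ricci tensor then vanishes formally. The norms $\sum_{i\le j}\lambda^{-i}\|\cdot\|_i$ are algebra norms, in which $g'$ is bounded. By induction, the corrections to derivatives of total order $j$ are $O(r\lambda^{j+c})$.

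Sum the Taylor series of the correction by Borel's method. Use a fixed cutoff for the terms of order at most $J$, and sufficiently narrow cutoffs for the others. ∎

*Proof of Lemma 2.3.* (a) The second condition in (2.2) determines the frame along $\mathcal C$. The first involves only the restrictions of the diffeomorphism and the frame to a slice. It is thus a Dirichlet problem for a map from $D$ into the orthonormal frame bundle of $g$, with $t$ as a parameter.

At the flat metric, an infinitesimal displacement $X$ and Lorentz transformation $\mathsf l$ give the linearization $(\Delta X+\operatorname{div}(\mathsf l\,dx),\ \Delta\mathsf l)$, up to signs. This system is triangular and invertible. Extend $g$ slightly beyond the wall and apply the implicit function theorem in $C^{2,\alpha}$. Differentiation in $t$, Schauder estimates and interpolation give the stated bounds. The resulting map is $C^1$-close to the identity and fixes the wall, so it is a diffeomorphism into $M_I$.

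(b) We first show that $g$ and $g_1$ agree to infinite order on the initial slice, up to a diffeomorphism fixing that slice and the wall. In Gaussian coordinates based on the slice, the two metrics have the same Taylor series. The walls become embeddings $\iota$ and $\iota_1$, which agree on $\Sigma$ and induce the same metric.

Suppose $\iota-\iota_1=t^lY+O(t^{l+1})$ with $l\ge1$. Comparing the induced metrics at order $t^{l-1}$ shows that $Y$ is orthogonal to $T\Sigma$ and to $\partial_t\iota+\partial_t\iota_1$. So $Y$ is nearly parallel to $N$. Comparing the spatial components at order $t^l$ shows that $Y$ is orthogonal to the vector-valued second fundamental form of $\Sigma$. This form is close to $-BN$, so $Y=0$.

The formal isometry so obtained solves (2.2) to infinite order on the initial slice. By the invertibility in (a), it has the same Taylor series as the actual solution of (2.2). In particular, that solution preserves the initial slice.

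(c) By the Sobolev inequality, $\nabla^j\mathrm{Riem}$ is bounded for $j\le s-3$. Take Riemann normal coordinates centered at an interior point of $S_t$. Since $D$ is convex and $g$ is close to $\eta$, they cover $M_{[t-3/2,t+3/2]}$. In these coordinates the metric is bounded in $C^{s-3}$, by the Jacobi equation.

The Codazzi equation and the derivative of the Gauss equation form a first order system for $A$. Its symbol is injective. Indeed, the Codazzi symbol forces a variation of $A$ to be $f\,\xi\otimes\xi$. The Gauss symbol then forces $f=0$ unless $A$ vanishes on $\ker\xi$. This cannot happen, because $\ker\xi$ meets $T\Sigma_t$, where $A>0$.

Interior Schauder estimates on $\mathcal C$ now bound $A$, and the embedding of the wall, in $C^{s-c}$. Straighten this embedding by a cutoff extension. We obtain a representative of $g$ with the standard wall, close to $\eta$ and bounded in $C^{s-c}$. Apply (a) to this representative. By uniqueness, the result is the given $\mathcal A$. ∎
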